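\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hc}{\mathcal H}
\newcommand{\ve}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\SO}{\mathrm{SO}(2)}
\newcommand{\GV}{\mathrm{GV}}
\newcommand{\gv}{\mathrm{gv}}
\newcommand{\eu}{\mathrm{eu}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{\bf A Milnor--Wood inequality for the Godbillon--Vey class via a determinant cocycle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Nariman asked whether the Godbillon--Vey number of a flat circle bundle over a surface of genus $g$ is bounded in terms of $g$ and $\ve$, when the generators of the holonomy are $\ve$-close to $\mathrm{PSL}_2(\R)$. For the standard generators and the $C^r$ distance we show that the answer is no if $r<3/2$ and yes if $r>3/2$. The best bound grows linearly in $g$ for $r>2$, as in the Milnor--Wood inequality, and like $g^{1/(r-1)}$ for $3/2<r<2$. For arbitrary generating sets there is no bound for any $r$. The upper bounds come from singular value estimates for a determinant cocycle. They also show that the Godbillon--Vey class is weakly bounded.
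\end{abstract}

\tableofcontents

\section{Introduction}

As in Milnor \cite{Mi} and Wood \cite{Wo}, we describe a flat circle bundle over a closed oriented surface of genus $g\ge2$ by its holonomy
\[
\rho:\Gamma_g=\langle a_1,b_1,\dots,a_g,b_g\mid [a_1,b_1]\cdots[a_g,b_g]\rangle\longrightarrow G .
\]
Here $G$ is the group of orientation preserving $C^\infty$ diffeomorphisms of $S^1=\R/2\pi\Z$. It contains the M\"obius group $G_1\cong\mathrm{PSL}_2(\R)$.

\medskip
\noindent The Euler number of $\rho$ obeys the Milnor--Wood inequality $|\eu(\rho)|\le 2g-2$. The Godbillon--Vey number $\GV(\rho)$ is proportional to it when $\rho$ takes values in $G_1$. With our signs, the reduced number
\begin{equation}
\gv(\rho):=\GV(\rho)-4\pi^2\,\eu(\rho)
\end{equation}
vanishes in that case. In general $\GV$ varies continuously \cite{Th}, and it is not bounded in terms of $g$. Motivated by Freedman's controlled Milnor--Wood inequality \cite{Fr}, Nariman asked whether $\GV(\rho)$ can be bounded in terms of $g$ and $\ve$ if $\rho$ sends a generating set to within $\ve$ of $G_1$ \cite[Sect.~3.4]{NY}.

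\medskip
\noindent The closest earlier results concern continuity. Hurder and Katok \cite{HK} extended $\GV$ to class $C^r$ for $r>3/2$, and Tsuboi \cite{Ts} showed that continuity fails below this exponent. Continuity does not answer the question, because $G_1$ is not compact. Even for generators near the identity, estimating the $C^r$ norms of the subwords of the relator gives only a bound exponential in $g$.

\medskip
\noindent In this paper we answer the question and find the order of the best bound. The answer depends on the norm. Let
\begin{equation}
N_r(\ve):=\{\,m\,h\,m'\mid m,m'\in G_1,\ h\in G,\ \|h-\Id\|_r\le\ve\,\},
\end{equation}
and let $V_r(g,\ve)$ be the supremum of $|\gv(\rho)|$ over all $\rho$ with $\rho(a_i),\rho(b_i)\in N_r(\ve)$ for every $i$. For such $\rho$,
\begin{equation}
|\GV(\rho)|\le 4\pi^2(2g-2)+V_r(g,\ve).
\end{equation}
We prove in Theorem \ref{main} that $V_r(g,\ve)=\infty$ for $r<3/2$. This includes the uniform norm used in \cite{Fr}. For $r>3/2$ we prove, uniformly in $g\ge2$ and $0<\ve\le1/2$, that
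\begin{equation}
V_r(g,\ve)\asymp
\begin{cases}
(g\ve)^2, & g\ve\le1,\\
(g\ve)^{1/(r-1)}, & g\ve\ge1,\quad 3/2<r<2,\\
g\ve, & g\ve\ge1,\quad r>2 .
\end{cases}
\end{equation}
At $r=2$ the upper and lower bounds differ by a logarithm, and we do not decide the single exponent $r=3/2$. Some restriction on the generators is necessary: if all generating sets are allowed, there is no bound for any $r$ (Proposition \ref{arbitrary}).

\medskip
\noindent The main tool is the determinant cocycle of the action of $G$ on the Sobolev space $H^{1/2}$. This cocycle and its relation to the Virasoro cocycle are due to Segal \cite{Se}; see also \cite{NS,TT}. Its finite dimensional analogue is bounded by a multiple of the rank \cite{DT}. Here the rank is infinite, and we replace it by a sum of singular values attached to one generator. This is close in spirit to McMullen's bounded primitive for the Weil--Petersson form \cite{Mc}. The lower bounds use the finite covers of $G_1$ glued along the rotations, a classical device for varying $\GV$ that goes back to Thurston; see \cite{Gh}.

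\medskip
\noindent We fix some notation. Products in $G$ are compositions, and $[a,b]=aba^{-1}b^{-1}$. The rotation by $\vartheta$ is $R_\vartheta\in\SO$. A vector field is identified with a real function $\xi=\sum_k\xi_ke^{ikx}$, and $\exp(t\xi)$ is its flow. For real $r\ge0$, $\|\cdot\|_r$ is the usual $C^r$ norm of periodic functions, a H\"older norm if $r\notin\Z$. The number $\|h-\Id\|_r$ is computed with the best lift of $h$ to $\R$. The letters $c,C$ denote positive constants that depend only on $r$, and $\asymp$ is equality up to such constants.

\section{Preliminaries}

This section collects what we use about group cocycles. The first subsection recalls the two characteristic numbers. The second gives a criterion for a smooth cocycle to be a coboundary.

\subsection{Characteristic numbers of flat circle bundles}

A \emph{cocycle} on a group $H$ is a map $\varphi:H\times H\to\R$ with $\varphi(1,h)=\varphi(h,1)=0$ and
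\begin{equation}\label{cocycle}
\varphi(f,h)+\varphi(fh,k)=\varphi(f,hk)+\varphi(h,k).
\end{equation}
The coboundaries are the maps $\delta\beta(f,h)=\beta(fh)-\beta(f)-\beta(h)$, where $\beta(1)=0$.

Consider a word $\mathbf w=[f_1,h_1]\cdots[f_p,h_p]$ in $H$. Let $s_1,\dots,s_{4p}$ be its letters $f_1,h_1,f_1^{-1},h_1^{-1},\dots$, and let $w_j=s_1\cdots s_j$. We set
\begin{equation}\label{pairing}
\langle\varphi,\mathbf w\rangle:=\sum_{j=1}^{4p-1}\varphi(w_j,s_{j+1})
-\sum_{i=1}^p\big(\varphi(f_i,f_i^{-1})+\varphi(h_i,h_i^{-1})\big).
\end{equation}
For a coboundary the sum telescopes:
\begin{equation}\label{telescope}
\langle\delta\beta,\mathbf w\rangle=\beta(w_{4p}).
\end{equation}
If $\mathbf w$ is the image of the relator under $\rho:\Gamma_g\to H$, then \eqref{pairing} is the value of $\rho^*\varphi$ on the fundamental class. We denote it by $\langle\varphi,\rho\rangle$. It does not change if we raise the genus by adding handles on which $\rho$ is trivial.

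For a lift $\tilde f$ of $f\in G$ put $\tau(\tilde f)=\frac1{4\pi^2}\int_0^{2\pi}(\tilde f(x)-x)\,dx$. The Euler cocycle and the Thurston cocycle \cite{Bo,Gh} are
\begin{equation}
E(f,h)=\tau(\tilde f\tilde h)-\tau(\tilde f)-\tau(\tilde h),\qquad
B(f,h)=\int_{S^1}\log h'\;d\log (fh)' .
\end{equation}
The first is independent of the lifts, and $|E|\le1$. We fix signs and normalizations by
\[
\eu(\rho)=\langle E,\rho\rangle,\qquad \GV(\rho)=\langle B,\rho\rangle .
\]

\subsection{Smooth cocycles and Lie algebra cocycles}

For $k\ge1$ let $G_k\subset G$ be the group of lifts of M\"obius maps through the covering $x\mapsto kx$. It is a connected Lie group, and the projection $\pi_k:G_k\to G_1$ is a $k$-fold covering with $\pi_k^{-1}(\SO)=\SO$. The inclusions of $\SO$ in $G_k$ and in $G$ are smooth homotopy equivalences.

For a smooth cocycle $\varphi$ on one of these groups we put
\[
\omega_\varphi(\xi,\eta)=\partial_s\partial_t\big|_{s=t=0}
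\big(\varphi(\exp s\xi,\exp t\eta)-\varphi(\exp t\eta,\exp s\xi)\big).
\]
Expanding to second order gives $\omega_B=2\int\xi''\eta'$ and $4\pi^2\omega_E=2\int\xi'\eta$. Hence
\begin{equation}\label{virasoro}
\omega_{B-4\pi^2E}(\xi,\eta)=-8\pi\sum_{k\ge2}(k^3-k)\im(\xi_k\eta_{-k}).
\end{equation}
We need the following instance of the van Est argument.

\begin{lemma}\label{vanest}
Let $H$ be $G$ or $G_k$. Let $\varphi$ be a smooth cocycle on $H$ that vanishes on $\SO\times\SO$ and has $\omega_\varphi=0$. Then $\varphi=\delta\beta$ for a function $\beta$ that vanishes on $\SO$.
\end{lemma}

\begin{proof}
Let $\theta$ be the $1$-form on $H$ whose value at $h$ on the left translate of $\xi$ is $\partial_t|_{t=0}\,\varphi(h,\exp t\xi)$. Write $\lambda_f$ for left translation. Differentiating \eqref{cocycle} at $k=1$ gives
\begin{equation}\label{theta}
\lambda_f^*\theta-\theta=d\big(\varphi(f,\cdot)\big).
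\end{equation}
So $d\theta$ is left invariant. As $\theta$ vanishes at the identity, the value of $d\theta$ there is $\omega_\varphi=0$. Thus $\theta$ is closed. Its restriction to $\SO$ is zero, so $\theta=d\beta$ with $\beta|_{\SO}=0$. By \eqref{theta}, the function $\beta(fh)-\beta(h)-\varphi(f,h)$ does not depend on $h$. Its value at $h=1$ is $\beta(f)$.
\end{proof}

\section{The determinant cocycle}

In this section we express $\gv$ by a cocycle that can be estimated uniformly in one of its arguments. The first two subsections construct the cocycle and identify its class. They follow \cite{Se}, with proofs included to fix the constants. The third subsection contains the estimates.

\subsection{The action on $H^{1/2}$}

Let $\Hc$ be the completion of $C^\infty(S^1,\mathbb C)/\mathbb C$ for the norm $\|u\|^2=\sum_n|n|\,|u_n|^2$. It has the orthonormal basis $e_n=e^{inx}/\sqrt{|n|}$, $n\ne0$. Write $\Hc=\Hc_+\oplus\Hc_-$ according to the sign of $n$, and let $F=\pm1$ on $\Hc_\pm$. The group $G$ acts by $U_fu=u\circ f^{-1}$. For $f\in G$ we define the smooth symmetric kernels
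\[
L_f(x,y)=\log\left|\frac{\sin\frac12(f(x)-f(y))}{\sin\frac12(x-y)}\right|,
\qquad \kappa_f=\partial_x\partial_yL_f .
\]

\begin{lemma}\label{kernel}
For smooth $u$ we have
\begin{equation}\label{form}
\|U_fu\|^2-\|u\|^2=\frac1{4\pi^2}\iint\kappa_f(x,y)\,|u(x)-u(y)|^2\,dx\,dy .
\end{equation}
The operator $U_f$ is bounded, and $U_f^*FU_f=F$. The map $f\mapsto U_f^*U_f-1$ is smooth from $G$ to the trace class operators. If $f\in G_1$, then $U_f$ is unitary.
\end{lemma}

\begin{proof}
The expansion $-\log|2\sin\frac z2|=\frac12\sum_{n\ne0}e^{inz}/|n|$ gives
\[
\|u\|^2=-\frac1{2\pi^2}\iint\log\big|2\sin\tfrac12(x-y)\big|\,u'(x)\overline{u'(y)}\,dx\,dy .
\]
We change variables by $f$ and integrate by parts to get
\[
\|U_fu\|^2-\|u\|^2=-\frac1{2\pi^2}\iint\kappa_f(x,y)\,u(x)\overline{u(y)}\,dx\,dy .
\]
This is \eqref{form}, because $\int\kappa_f(x,y)\,dy=0$. The kernel is smooth and depends smoothly on $f$, which gives the boundedness and the trace class statement. The form $\langle Fu,v\rangle=\frac1{2\pi i}\int\bar v\,du$ is invariant under $G$. Finally, for $f\in G_1$ one has $2L_f(x,y)=\log f'(x)+\log f'(y)$, so $\kappa_f=0$.
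\end{proof}

\noindent Let $P_f=U_fU_f^*$ and $T_f=\frac12\log P_f$. Since $P_fFP_f=F$, the self-adjoint trace class operator $T_f$ anticommutes with $F$. Hence its eigenvalues come in pairs $\pm t_n(f)$, where
\[
t_1(f)\ge t_2(f)\ge\dots\ge0
\]
are the singular values of $T_f:\Hc_+\to\Hc_-$. The operator $e^{-T_f}U_f$ is unitary and preserves the form $\langle Fu,v\rangle$, so it commutes with $F$. Write
\[
U_f=\begin{pmatrix}\mathsf a_f&\mathsf b_f\\ \mathsf c_f&\mathsf d_f\end{pmatrix}
\qquad\text{on }\ \Hc_+\oplus\Hc_- .
\]
It follows that $\mathsf a_f$ is invertible and that
\begin{equation}\label{Z}
Z_f:=\mathsf c_f\mathsf a_f^{-1}=\tanh T_f\big|_{\Hc_+}=(P_f-1)(P_f+1)^{-1}\big|_{\Hc_+}.
\end{equation}
The singular values of $Z_f$ are $\tanh t_n(f)$; in particular $\|Z_f\|<1$. As $P_f^{-1}=U_{f^{-1}}^*U_{f^{-1}}$, Lemma \ref{kernel} shows that $Z_f$ depends smoothly on $f$ in trace norm. The identity $U_{f^{-1}}=FU_f^*F$ gives
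\begin{equation}\label{Y}
\mathsf a_f^{-1}\mathsf b_f=-Z_{f^{-1}}^* .
\end{equation}

\begin{lemma}\label{subadditive}
For $m,m'\in G_1$ we have $t_n(mfm')=t_n(f)=t_n(f^{-1})$. Moreover, for every $n$,
\[
\sum_{i\le n}t_i(fh)\le\sum_{i\le n}t_i(f)+\sum_{i\le n}t_i(h).
\]
\end{lemma}

\begin{proof}
The sum $\sum_{i\le n}t_i(f)$ is the logarithm of the norm of the exterior power $\Lambda^nU_f$. This norm is submultiplicative, and it is unchanged by unitary factors and by taking adjoints.
\end{proof}

\subsection{Comparison with the Godbillon--Vey cocycle}

Using the power series of the logarithm, we define the smooth function
\begin{equation}
W(f,h):=\im\Tr\log\big(1-Z_{f^{-1}}^*Z_h\big).
\end{equation}
It vanishes if $f$ or $h$ lies in $G_1$. It also vanishes if $h=f^{-1}$, since the operator is then self-adjoint.

\begin{lemma}\label{Wcocycle}
The function $W$ is a cocycle, and
\begin{equation}\label{omegaW}
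\omega_W(\xi,\eta)=\frac13\sum_{k\ge2}(k^3-k)\im(\xi_k\eta_{-k}).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Z} and \eqref{Y},
\[
\mathsf a_{fh}=\mathsf a_f\mathsf a_h+\mathsf b_f\mathsf c_h=\mathsf a_f\big(1-Z_{f^{-1}}^*Z_h\big)\mathsf a_h .
\]
So $W(f,h)$ is an argument of the Fredholm determinant $D(f,h)=\det(\mathsf a_{fh}\mathsf a_h^{-1}\mathsf a_f^{-1})$. Both $D(f,h)D(fh,k)$ and $D(f,hk)D(h,k)$ equal $\det(\mathsf a_{fhk}\mathsf a_k^{-1}\mathsf a_h^{-1}\mathsf a_f^{-1})$. Thus $W$ satisfies \eqref{cocycle} modulo $2\pi$. Since $W$ is continuous and $G$ is connected, it satisfies \eqref{cocycle} exactly.

Let $\dot Z_\xi$ be the derivative of $Z_{\exp t\xi}$ at $t=0$. Differentiating $Z_f\mathsf a_fe_n=\mathsf c_fe_n$ shows that $\dot Z_\xi e_n$ is the $\Hc_-$ component of $-\xi e_n'$. For $m,n\ge1$ its coefficient on $e_{-m}$ is $-i\sqrt{mn}\,\xi_{-m-n}$. Therefore
\[
\omega_W(\xi,\eta)=2\im\Tr(\dot Z_\xi^*\dot Z_\eta)=2\sum_{m,n\ge1}mn\,\im(\xi_{m+n}\eta_{-m-n}).
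\]
It remains to use $\sum_{m+n=k}mn=(k^3-k)/6$.
\end{proof}

\begin{proposition}\label{formula}
The cocycles $B$ and $4\pi^2E-24\pi W$ are cohomologous. For every $\rho:\Gamma_g\to G$, in the notation of \eqref{pairing},
\begin{equation}\label{gvW}
\gv(\rho)=-24\pi\sum_{j=1}^{4g-1}W(w_j,s_{j+1}).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{virasoro} and \eqref{omegaW}, Lemma \ref{vanest} applies to $B-4\pi^2E+24\pi W$. The formula follows from \eqref{telescope} and $W(f,f^{-1})=0$.
\end{proof}

\subsection{Singular value estimates}

We first bound $W$ by the numbers $t_n$, and then bound these by the $C^r$ norm.

\begin{lemma}\label{Wbound}
For all $f,h\in G$,
\[
|W(f,h)|\le\frac\pi2\sum_{n\ge1}\tanh t_n(f)\,\tanh t_n(h).
\]
\end{lemma}

\begin{proof}
Let $\mu_j$ be the eigenvalues of $X=Z_{f^{-1}}^*Z_h$. They lie in the open unit disc. By Lidskii's theorem, $W(f,h)=\sum_j\arg(1-\mu_j)$. For $|\mu|<1$ we have $|\arg(1-\mu)|\le\arcsin|\mu|\le\frac\pi2|\mu|$. Weyl's inequality bounds $\sum_j|\mu_j|$ by the trace norm of $X$. Horn's inequality bounds that norm by the sum of the products of the singular values of the two factors. For these three facts see \cite[Ch.~1 and 3]{Si}.
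\end{proof}

\noindent The next proposition is a nonlinear counterpart of the decay of singular values of Hankel operators with H\"older symbols \cite{Pe}.

\begin{proposition}\label{decay}
Let $r>1$ and $\alpha=\min(r-1,5/4)$. If $0<\ve\le1/2$ and $f\in N_r(\ve)$, then
\[
t_n(f)\le C\ve\,n^{-\alpha}\qquad(n\ge1).
\]
\end{proposition}

\begin{proof}
By Lemma \ref{subadditive} we may assume $\|f-\Id\|_r\le\ve$. Then $\frac12\le f'\le\frac32$ and $\|f'-1\|_\alpha\le C\ve$.

We begin with the kernel. Work with a lift of $f$, take $0<|x-y|\le\pi$, and put $q=(f(x)-f(y))/(x-y)\in[\frac12,\frac32]$. The function $\psi(z)=\log(\sin(z/2)/z)$ is smooth for $|z|\le3\pi/2$, and
\[
L_f=\log q+\big(\psi(f(x)-f(y))-\psi(x-y)\big).
\]
The derivatives $\partial_x$ and $\partial_x\partial_y$ of the second summand are $O(\ve)$. For the first summand,
\[
\partial_x\log q=\frac{f'(x)-q}{q\,(x-y)},\qquad
\partial_x\partial_y\log q=\frac{f'(x)f'(y)-q^2}{q^2(x-y)^2},
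\]
and
\[
f'(x)f'(y)-q^2=(f'(x)-q)(f'(y)-q)+q\,\big(f'(x)+f'(y)-2q\big).
\]
Since $q$ is the mean of $f'$ between $x$ and $y$, both $f'(x)-q$ and $f'(y)-q$ are $O(\ve|x-y|^{\min(\alpha,1)})$. The last bracket is $O(\ve|x-y|^\alpha)$. For $\alpha>1$ this holds because the bracket vanishes when $f'$ is affine. Hence
\begin{equation}\label{kappa}
|\kappa_f(x,y)|\le C\ve\,|x-y|^{\alpha-2}.
\end{equation}

From now on $|x-y|$ is the distance on $S^1$. Fix $n\ge1$ and put
\[
\nu(x)=\int_{|x-y|>1/n}\kappa_f(x,y)\,dy .
\]
We claim that
\begin{equation}\label{nu}
|\nu(x)|\le C\ve\,n^{1-\alpha}.
\end{equation}
If $\alpha\le1$, we use $\nu(x)=(\partial_xL_f)(x,x-\frac1n)-(\partial_xL_f)(x,x+\frac1n)$ and the formula for $\partial_x\log q$. If $\alpha>1$, we use $\int\kappa_f\,dy=0$ and integrate \eqref{kappa} over $|x-y|\le1/n$.

Next we estimate the quadratic form $Q(u)=\|U_fu\|^2-\|u\|^2$. By Parseval's identity,
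\[
\iint\frac{|u(x)-u(y)|^2}{|x-y|^2}\,dx\,dy\le C\|u\|^2 .
\]
Together with \eqref{form} and \eqref{kappa}, this gives $|Q(u)|\le C\ve\|u\|^2$, so $t_1(f)\le C\ve$. It also shows that the region $|x-y|\le1/n$ contributes at most $C\ve n^{-\alpha}\|u\|^2$ to \eqref{form}.

Represent $u$ by a function of mean zero. The remaining region contributes
\begin{equation}\label{far}
\frac1{2\pi^2}\Big(\int\nu\,|u|^2\,dx-\langle Ku,u\rangle_{L^2}\Big),
\end{equation}
where $K$ is the self-adjoint operator on $L^2(S^1)$ whose kernel is $\kappa_f$ restricted to $|x-y|>1/n$. By \eqref{kappa} and $\alpha<3/2$, the Hilbert--Schmidt norm of $K$ is at most $C\ve n^{3/2-\alpha}$. So $K$ has norm at most $C\ve n^{1-\alpha}$ on the orthogonal complement of its $n$ leading eigenfunctions.

Suppose that $u$ lies in this complement and that $u_j=0$ for $|j|\le n$. These conditions define a closed subspace of $\Hc$ of codimension at most $3n$. On it $\|u\|_{L^2}^2\le2\pi\|u\|^2/n$, so \eqref{nu} and \eqref{far} give
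\[
|Q(u)|\le C\ve\,n^{-\alpha}\|u\|^2 .
\]
The positive eigenvalues of $U_f^*U_f-1$ are the nonzero numbers $e^{2t_j(f)}-1$. The min-max principle now yields $t_{3n+1}(f)\le C\ve n^{-\alpha}$. As the $t_j(f)$ decrease, this and the bound on $t_1(f)$ finish the proof.
\end{proof}

\section{The Milnor--Wood inequality for $\GV$}

We now apply the determinant cocycle to surface groups. We derive the upper bounds first, and then construct representations that attain them.

\subsection{The upper bounds}

For $f\in G$ let $\ell(f)=\sum_n\tanh t_n(f)$. This number is finite, vanishes on $G_1$, and depends only on the double coset $G_1fG_1$. The first inequality needs no smallness assumption.

\begin{theorem}\label{linear}
For every $\rho:\Gamma_g\to G$,
\[
\big|\GV(\rho)-4\pi^2\eu(\rho)\big|\le24\pi^2\sum_{i=1}^g\big(\ell(\rho(a_i))+\ell(\rho(b_i))\big).
\]
\end{theorem}

\begin{proof}
Lemma \ref{Wbound} gives $|W(f,h)|\le\frac\pi2\ell(h)$ for all $f$. We insert this in \eqref{gvW}. Each generator occurs twice in the relator, and $\ell(h^{-1})=\ell(h)$.
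\end{proof}

\begin{remark}{\rm
A class of degree two is weakly bounded \cite{NR} if it has a representative $\varphi$ with $\sup_f|\varphi(f,h)|<\infty$ for each $h$. The cocycle $4\pi^2E-24\pi W$ has this property. So the Godbillon--Vey class of $G$ is weakly bounded, although it is not bounded. Finitely generated groups with such classes were first constructed in \cite{FS}. Weak boundedness for foliated sphere bundles is studied in \cite{Ma}.
}\end{remark}

\noindent For $r>3/2$ and $z>0$ we set
\[
\Phi_r(z)=
\begin{cases}
z^2,& z\le1,\\
z^{\max(1,\,1/(r-1))},& z\ge1 .
\end{cases}
\]

\begin{proposition}\label{upper}
Let $r>3/2$ and $0<\ve\le1/2$. If $r\ne2$, then $V_r(g,\ve)\le C\,\Phi_r(g\ve)$. For $r=2$ we have $V_2(g,\ve)\le C\,\Phi_2(g\ve)\log(2+g\ve)$.
\end{proposition}

\begin{proof}
Put $z=g\ve$. Let $\alpha>1/2$ be as in Proposition \ref{decay}, and let $\gamma_n=\frac1n\sum_{i\le n}i^{-\alpha}$. Each $w_j$ is a product of at most $4g$ letters. So Lemma \ref{subadditive} and Proposition \ref{decay} give
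\[
t_n(w_j)\le\frac1n\sum_{i\le n}t_i(w_j)\le Cz\gamma_n .
\]
Since $\tanh t\le\min(1,t)$, Lemma \ref{Wbound} and \eqref{gvW} yield
\[
|\gv(\rho)|\le Cz\,S,\qquad S:=\sum_{n\ge1}n^{-\alpha}\min(1,z\gamma_n).
\]
The series $\sum n^{-\alpha}\gamma_n$ converges because $\alpha>1/2$. Hence $S\le Cz$, which settles the case $z\le1$.

Let $z\ge1$. If $\alpha>1$, then $S\le C$. If $\alpha<1$, then $\gamma_n\le Cn^{-\alpha}$, and
\[
S\le\sum_{n\le z^{1/\alpha}}n^{-\alpha}+Cz\sum_{n>z^{1/\alpha}}n^{-2\alpha}\le Cz^{1/\alpha-1}.
\]
If $\alpha=1$, then $\gamma_n\le C\log(2n)/n$. Splitting the sum at $n=z^2$ gives $S\le C\log(2z)$.
\end{proof}

\subsection{Representations from covers of the M\"obius group}

Let $G_1$ act on the hyperbolic disc with centre $o$. The field $X_\phi=\cos(x-\phi)$ generates the unit speed translation along a diameter. We orient the disc so that the velocities of $X_0$ and $X_{\pi/2}$ at $o$ form a positive orthonormal basis. The signed area $\mathcal A(f,h)$ of the geodesic triangle $(o,fo,fho)$ is a smooth cocycle on $G_1$.

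A field $\xi$ in the Lie algebra of $G_1$ lifts to the field $\xi^{(k)}(x)=k^{-1}\xi(kx)$ in that of $G_k$. Its flow is $x\mapsto k^{-1}\exp(t\xi)(kx)$. So for $\xi$ in a fixed bounded set and $|t|\le1$,
\begin{equation}\label{scaling}
\|\exp(t\xi^{(k)})-\Id\|_r\le C\,|t|\,k^{r-1}\qquad(r\ge0).
\end{equation}

\begin{lemma}\label{area}
Let $\mathbf w$ be a product of $p$ commutators in $G_k$ whose value is a rotation $R$. Then $R^{-1}=[m,m']$ for some $m,m'\in G_1$. For any such pair, the representation $\rho$ of $\Gamma_{p+1}$ defined by $\mathbf w\,[m,m']$ satisfies
\[
\gv(\rho)=-2\pi\Big(k-\frac1k\Big)\,\mathrm{Area}(\mathbf w).
\]
Here $\mathrm{Area}(\mathbf w)$ is the signed area of the closed geodesic polygon with vertices $o,\pi_k(w_1)o,\dots,\pi_k(w_{4p})o=o$.
\end{lemma}

\begin{proof}
The commutator of two translations of length $t$ along perpendicular geodesics has trace $2-4\sinh^4(t/2)$, which takes every value in $[-2,2]$. Exchanging the two factors inverts the commutator. After a conjugation we therefore obtain any rotation.

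By \eqref{omegaW} we have $\omega_W(X_0^{(k)},X_{\pi/2}^{(k)})=\frac1{12}(k-\frac1k)$, while $\omega_{\mathcal A}(X_0,X_{\pi/2})=1$. Both forms vanish when one argument is a constant field. Lemma \ref{vanest} gives
\[
W=\tfrac1{12}\big(k-\tfrac1k\big)\,\pi_k^*\mathcal A+\delta\beta\quad\text{on }G_k,\qquad\beta|_{\SO}=0 .
\]
In \eqref{gvW} the last four terms vanish, because their letters lie in $G_1$. So $\gv(\rho)=-24\pi\langle W,\mathbf w\rangle$. By \eqref{telescope}, $\langle\delta\beta,\mathbf w\rangle=\beta(R)=0$. Finally $\langle\pi_k^*\mathcal A,\mathbf w\rangle=\mathrm{Area}(\mathbf w)$, as $\mathcal A(f,f^{-1})=0$.
\end{proof}

\noindent We apply the lemma first to a small square and then to a triangle.

\begin{lemma}\label{square}
There are $t_0>0$ and continuous functions $A_\pm(t)=t^2+O(t^3)$ on $[0,t_0]$ with the following property. For $k\ge2$ and $0<t\le t_0$ there are representations $\rho^\pm_{k,t}$ of $\Gamma_2$ such that
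\[
\eu(\rho^\pm_{k,t})=0,\qquad\GV(\rho^\pm_{k,t})=\pm2\pi\Big(k-\frac1k\Big)A_\pm(t).
\]
The images of $a_1,b_1$ lie in $G_k$, within $Ctk^{r-1}$ of the identity in $C^r$. The images of $a_2,b_2$ lie in $G_1$, within $Ct$ of the identity.
\end{lemma}

\begin{proof}
The bracket of $X_0$ and $X_{\pi/2}$ is a constant field $\pm1$. So the commutator of $\exp(tX_0)$ and $\exp(tX_{\pi/2})$ has the form $\exp(t^2(\pm1+O(t)))$. For small $t>0$ it is elliptic, with a fixed point at distance $O(t)$ from $o$. Conjugate by the translation that takes this point to $o$. We obtain fields $\xi_t=X_0+O(t)$ and $\eta_t=X_{\pi/2}+O(t)$, continuous in $t$, with
\[
[\exp t\xi_t,\exp t\eta_t]=R_{\vartheta(t)},\qquad\vartheta(t)=\pm t^2+O(t^3).
\]
By continuity this identity also holds for the flows on $\R$. Hence the word $\mathbf w=[\exp t\xi_t^{(k)},\exp t\eta_t^{(k)}]$ has the value $R_{\vartheta(t)/k}$.

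Choose $s\in(0,t)$ with $\vartheta(s)=\vartheta(t)/k$. We close $\mathbf w$ by $[\exp s\eta_s,\exp s\xi_s]$ and call the result $\rho^-_{k,t}$. The relation holds for the lifts to $\R$, so the Euler number is zero. The polygon of $\mathbf w$ does not depend on $k$. In normal coordinates at $o$, its vertices are within $O(t^2)$ of those of a positively oriented square of side $t$. So its area $A_-(t)$ is $t^2+O(t^3)$. Lemma \ref{area} and \eqref{scaling} give the claims. Exchanging $\xi$ and $\eta$ gives $\rho^+_{k,t}$.
\end{proof}

\begin{lemma}\label{triangle}
Let $0<\sigma\le1$, and let $k\ge2$ and $M,N\ge1$ be integers. There is a representation $\rho$ of $\Gamma_{3MN+1}$ with
\[
|\gv(\rho)|\ge c\,kM\sigma^2,
\]
such that each standard generator is mapped either into $G_1$ or to within $C\sigma k^{r-1}/N$ of the identity in $C^r$.
\end{lemma}

\begin{proof}
Take an equilateral hyperbolic triangle of side $\sigma$ with vertices $p_1,p_2$ and $p_3=o$. Its area is at least $c\sigma^2$. Choose successively $y_j=\exp(\sigma X_{\phi_j})$, $j=1,2,3$, with $y_1\cdots y_j\,o=p_j$. Then $y_1y_2y_3$ is a rotation. Put
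\[
f_j=\exp\Big(\frac{\sigma}{2N}X_{\phi_j}^{(k)}\Big),\qquad R=R_{\pi/k}.
\]
The rotation $R$ reverses each field $X_\phi^{(k)}$, so $[f_j,R]=f_j^2$. Hence the word
\[
\mathbf w=\big([f_1,R]^N[f_2,R]^N[f_3,R]^N\big)^M
\]
projects to $(y_1y_2y_3)^M$, and its value is a rotation.

The partial products of $[f_j,R]$ are $f_j$, $f_jR$, $f_j^2R$ and $f_j^2$, and $\pi_k(R)$ fixes $o$. So the polygon of $\mathbf w$ runs along the sides of the triangle, and then along those of $M-1$ rotated copies with the same orientation. Thus $|\mathrm{Area}(\mathbf w)|\ge cM\sigma^2$. We conclude by Lemma \ref{area} and \eqref{scaling}.
\end{proof}

\noindent The same examples show why the generating set has to be restricted.

\begin{proposition}\label{arbitrary}
Let $g\ge3$, $r\ge0$ and $\ve>0$. Then $|\GV(\rho)|$ is unbounded on the representations of $\Gamma_g$ that map some generating set of $2g$ elements into $N_r(\ve)$.
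\end{proposition}

\begin{proof}
It suffices to take $g=3$. Fix a small $t$ with $A_-(t)\ne0$ and $\vartheta(t)/\pi$ irrational. Extend $\rho^-_{k,t}$ to a representation $\rho$ of $\Gamma_3$ by $\rho(b_3)=1$ and $\rho(a_3)=\exp(sX_0^{(k)})$, with $s>0$ so small that $\rho(a_3)\in N_r(\ve)$. By \eqref{pairing} this does not change $\GV$, whose absolute value tends to infinity with $k$.

Let $H$ be the closure in $G_k$ of the group generated by $\rho([a_2,b_2])$ and $\rho(a_3)$. The first element is an irrational rotation, so $H\supset\SO$. The second does not normalize $\SO$. The Lie algebra of $\SO$ is a maximal proper subalgebra of that of $G_k$, and therefore $H=G_k$.

So there are words $v,v'$ in $a_2,b_2,a_3$ such that $\rho(a_1v)$ and $\rho(b_1v')$ are within $\ve$ of the identity in $C^r$. The set $\{a_1v,b_1v',a_2,b_2,a_3,b_3\}$ generates $\Gamma_3$ and is mapped into $N_r(\ve)$.
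\end{proof}

\subsection{The order of the best bound}

\begin{theorem}\label{main}
Let $g\ge2$ and $0<\ve\le1/2$.
\begin{enumerate}
\item If $0\le r<3/2$, then $V_r(g,\ve)=\infty$. In fact, every real number equals $\GV(\rho)$ for some $\rho$ with $\eu(\rho)=0$ that maps the standard generators to within $\ve$ of the identity in $C^r$.
\item If $r>3/2$ and $r\ne2$, then
\[
c\,\Phi_r(g\ve)\le V_r(g,\ve)\le C\,\Phi_r(g\ve).
\]
\item If $r=2$, then
\[
c\,\Phi_2(g\ve)\le V_2(g,\ve)\le C\,\Phi_2(g\ve)\log(2+g\ve).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
For the first statement we may take $g=2$. The trivial representation gives the value $0$. Let $v\ne0$. For large $k$, Lemma \ref{square} and the intermediate value theorem give a sign and a parameter $t\le C\sqrt{|v|/k}$ with $\GV(\rho^\pm_{k,t})=v$. The generators are then within $C\sqrt{|v|}\,(k^{r-3/2}+k^{-1/2})$ of the identity. This tends to zero as $k\to\infty$.

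Now let $r>3/2$. The upper bounds are Proposition \ref{upper}. If $g\le3$, then $\Phi_r(g\ve)\asymp\ve^2$, and the lower bound follows from Lemma \ref{square} with $k=2$ and $t=c\ve$.

Let $g\ge4$, and put $n=\lfloor(g-1)/3\rfloor\ge g/6$. After adding trivial handles, Lemma \ref{triangle} gives a representation of $\Gamma_g$ whenever $MN\le n$. There is a constant $C_0\ge1$ such that it maps the standard generators into $N_r(\ve)$ if
\[
C_0\,\sigma\,(k/2)^{r-1}\le N\ve .
\]
Put $y=n\ve/C_0$. Then $y\asymp g\ve$, so $\Phi_r(y)\asymp\Phi_r(g\ve)$. We choose the parameters as follows.
\begin{itemize}
\item If $y\le1$, take $\sigma=y$, $k=2$, $M=1$ and $N=n$. Then $|\gv(\rho)|\ge cy^2$.
\item If $y\ge1$ and $r<2$, take $\sigma=1$, $k=\lfloor2y^{1/(r-1)}\rfloor$, $M=1$ and $N=n$. Then $|\gv(\rho)|\ge cy^{1/(r-1)}$.
\item If $y\ge1$ and $r\ge2$, take $\sigma=1$, $k=2$, $N=\lceil C_0/\ve\rceil\le n$ and $M=\lfloor n/N\rfloor\ge y/4$. Then $|\gv(\rho)|\ge cy$.
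\end{itemize}
In each case $|\gv(\rho)|\ge c\,\Phi_r(y)$.
\end{proof}

\begin{remark}{\rm
In all our examples each generator is either a M\"obius map or close to the identity. So Theorem \ref{main} is unchanged if $N_r(\ve)$ is defined with a M\"obius factor on one side only. Two borderline points remain open: whether $V_{3/2}(g,\ve)$ is finite, and whether the logarithm can be removed at $r=2$.
}\end{remark}

\begin{thebibliography}{99}

\bibitem{Bo} R. Bott, \emph{On the characteristic classes of groups of diffeomorphisms}, Enseign. Math. (2) \textbf{23} (1977), 209--220.

\bibitem{DT} A. Domic and D. Toledo, \emph{The Gromov norm of the Kaehler class of symmetric domains}, Math. Ann. \textbf{276} (1987), 425--432.

\bibitem{Fr} M. Freedman, \emph{Controlled Mather--Thurston theorems}, arXiv:2006.00374.

\bibitem{FS} R. Frigerio and A. Sisto, \emph{Central extensions and bounded cohomology}, Ann. H. Lebesgue \textbf{6} (2023), 225--258.

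\bibitem{Gh} \'E. Ghys, \emph{L'invariant de Godbillon--Vey}, S\'eminaire Bourbaki, Exp. 706, Ast\'erisque \textbf{177--178} (1989), 155--181.

\bibitem{HK} S. Hurder and A. Katok, \emph{Differentiability, rigidity and Godbillon--Vey classes for Anosov flows}, Publ. Math. IH\'ES \textbf{72} (1990), 5--61.

\bibitem{Ma} S. Maruyama, \emph{Weak boundedness of characteristic classes for foliated sphere bundles}, arXiv:2612.03386.

\bibitem{Mc} C. McMullen, \emph{The moduli space of Riemann surfaces is K\"ahler hyperbolic}, Ann. of Math. \textbf{151} (2000), 327--357.

\bibitem{Mi} J. Milnor, \emph{On the existence of a connection with curvature zero}, Comment. Math. Helv. \textbf{32} (1958), 215--223.

\bibitem{NS} S. Nag and D. Sullivan, \emph{Teichm\"uller theory and the universal period mapping via quantum calculus and the $H^{1/2}$ space on the circle}, Osaka J. Math. \textbf{32} (1995), 1--34.

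\bibitem{NY} S. Nariman and M. Yazdi, \emph{Problem list on foliations and diffeomorphism groups}, arXiv:2503.18274.

\bibitem{NR} W. Neumann and L. Reeves, \emph{Central extensions of word hyperbolic groups}, Ann. of Math. \textbf{145} (1997), 183--192.

\bibitem{Pe} V. Peller, \emph{Hankel operators and their applications}, Springer, 2003.

\bibitem{Se} G. Segal, \emph{Unitary representations of some infinite dimensional groups}, Comm. Math. Phys. \textbf{80} (1981), 301--342.

\bibitem{Si} B. Simon, \emph{Trace ideals and their applications}, 2nd ed., Amer. Math. Soc., 2005.

\bibitem{TT} L. Takhtajan and L.-P. Teo, \emph{Weil--Petersson metric on the universal Teichm\"uller space}, Mem. Amer. Math. Soc. \textbf{183} (2006), no. 861.

\bibitem{Th} W. Thurston, \emph{Noncobordant foliations of $S^3$}, Bull. Amer. Math. Soc. \textbf{78} (1972), 511--514.

\bibitem{Ts} T. Tsuboi, \emph{On the Hurder--Katok extension of the Godbillon--Vey invariant}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{37} (1990), 255--262.

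\bibitem{Wo} J. Wood, \emph{Bundles with totally disconnected structure group}, Comment. Math. Helv. \textbf{46} (1971), 257--273.

\end{thebibliography}

\end{document}
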